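\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{itheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\NTIME}{\mathsf{NTIME}}
\newcommand{\eps}{\varepsilon}

\title{Perfect Zero-Knowledge PCPs with Optimal Query Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every $\eps>0$ and every language in $\NTIME(T)$, we construct binary PCPs of any length $N\ge T\polylog T$ that are verified with a constant number of non-adaptive queries and are perfect zero knowledge against adversaries that adaptively read $(1-\eps)N$ bits. Previous constant-query constructions tolerate at most a $1/\polylog N$ fraction of the proof. The result holds for $T$ and $N$ up to exponential, so it covers $\#\mathsf P$ and $\mathsf{NEXP}$. If the prover must work efficiently from an arbitrary witness, we obtain the fraction $1-1/q-\eps$ over $\F_q$, which is optimal for proofs that determine the witness.

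The main tool is a version of Dinur's gap amplification that increases soundness and zero knowledge together. We combine it with a Reed--Solomon proof of proximity in which any $k$ symbols reveal only the residue of the encoded polynomial modulo a polynomial of degree at most $k$.
\end{abstract}

\section{Introduction}

A zero-knowledge proof \cite{GMR89} establishes a statement while teaching the verifier nothing that it could not have generated alone. A probabilistically checkable proof (PCP) \cite{AS98,ALMSS98} establishes a statement to a verifier that inspects a few bits of it. A proof with both properties must make its validity visible almost everywhere, while keeping the witness out of reach of a reader who inspects a large part of it.

\paragraph{Zero-knowledge PCPs.}
Kilian, Petrank and Tardos \cite{KPT97} introduced such proofs, with statistical zero knowledge and an adaptive honest verifier. The two main parameters are the length $N$ and the \emph{query bound} $b$, which is the number of symbols that a malicious verifier may read.

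Gur, O'Connor and Spooner \cite{GOS24} obtained perfect zero-knowledge PCPs (PZK-PCPs) for $\#\mathsf P$, with exponential length and polynomially many non-adaptive queries. They then reached $\mathsf{NEXP}$ with $O(1)$ queries, and $\mathsf{NP}$ with $O(1)$ queries and length $\poly(n,b)$ \cite{GOS25}. For $\NTIME(T)$ with polynomial $T$ and $b$, the length was reduced to $\tilde O(T+b^2)$ in \cite{ZOGS26}, and to $(T+b)\polylog(T+b)$ by Park and Fan \cite{PF26}. Bafna and Vyas \cite{BV26} obtain $b=\Omega(N/\log n)$ over a large alphabet, with $O(\sqrt N)$ queries and without an efficient simulator.

In all of these results $b/N$ tends to zero. The standard ways of reducing query complexity contribute to this. Composition and gap amplification lengthen the proof, and they make each new symbol depend on several old ones. This leaves a basic question.
\begin{center}
\emph{What fraction of a constant-query PCP can be read without learning anything?}
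\end{center}

\subsection{Our results}

We show that the answer is any constant below $1$. The first theorem uses the model of \cite{GOS24}: the prover is unbounded and receives only the instance, and the simulator runs in expected polynomial time.

\begin{itheorem}[see Theorem~\ref{thm:main}(a)]\label{i1}
Let $\eps>0$ and $T\polylog T\le N\le 2^{\poly(n)}$. Every language in $\NTIME(T)$ has a binary PCP of length $N$, with $O_\eps(1)$ non-adaptive queries, that is perfect zero knowledge against $(1-\eps)N$ adaptive queries.
\end{itheorem}

Equivalently, query bound $b$ costs length
\[(1+\eps)\,b+T\polylog T.\]
The verifier runs in time $\poly(n)$, and $k$ queries are simulated in expected time $\poly(n,k)$ even when $N$ is exponential. Thus Theorem~\ref{i1} strengthens the results of \cite{GOS24,GOS25} for $\#\mathsf P$ and $\mathsf{NEXP}$. Unless $\mathsf{NP}\subseteq\mathsf{BPP}$, one cannot replace $\eps$ by $o(1)$ and keep the number of queries constant (Proposition~\ref{prop:lower}(a)).

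The second theorem is for relations, where the prover must be efficient and is handed an arbitrary witness.

\begin{itheorem}[see Theorem~\ref{thm:main}(b)]\label{i2}
In the same range, every relation in $\NTIME(T)$ has a constant-query non-adaptive PCP of length $N$ over $\F_q$, with a $\poly(N)$-time prover, that is perfect zero knowledge against $(1-1/q-\eps)N$ adaptive queries.
\end{itheorem}

For $q=2$ the length is $(2+\eps)b+T\polylog T$, and the simulator is exact in strict polynomial time on fair coins. This improves the length in \cite{PF26}. It also answers two questions posed there, on strict simulation and on superpolynomial query bounds. The honest proof determines the witness, and for such proofs the constant $1-1/q$ is optimal (Proposition~\ref{prop:lower}(b)).

\begin{remark}
We settle the dependence on $b$, but not the exponent in $T\polylog T$. Without zero knowledge, Gay and Jeronimo \cite{GJ26} achieve length $O(n\log n)$ for Circuit-SAT. We do not know whether PZK-PCPs of length $O(n\log n+b)$ exist with $O(1)$ queries.
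\end{remark}

\section{Techniques}

Call a constraint system \emph{$\theta$-good} if false statements violate more than a $\theta$ fraction of its constraints, and any $\theta$ fraction of an honest assignment can be simulated. We start from a $1/\polylog$-good system and repeatedly double $\theta$, following the outline of Dinur \cite{Din07}.

\subsection{Sharing versus copying}

Graph powering gives a copy of each label to all nearby vertices. We give them secret shares instead. The nodes of the new graph are walks in the old one, and each old edge is simulated by a large family of paths. We show that a set of nodes of small density $\theta$ obstructs only an $O(\theta/t)$ fraction of these families, where $t$ is the walk length. Applied to the violated nodes, this gives soundness. Applied to the queried nodes, it gives zero knowledge.

Proving a statement by a simulated computation on shares is due to Ishai, Kushilevitz, Ostrovsky and Sahai \cite{IKOS07}. Bafna, Nguyen and Zhang \cite{BNZ26} replace copying by sharing to amplify the gap of local Hamiltonians over high-dimensional expanders. Our construction is classical and uses ordinary expanders, replicated secret sharing \cite{ISN87}, and walks of varying length as in \cite{RS07}.

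\subsection{Hiding a polynomial from its residues}

Amplification makes the labels longer. To shorten labels of $s$ bits again, we need an inner proof that loses only a factor $\polylog s$ in $\theta$. The same inner proof supplies our initial system.

The Reed--Solomon proof of Ben-Sasson and Sudan \cite{BS08} writes $f(X)=Q(X,q(X))$ and recurses on the rows and columns of $Q$. Like \cite{PF26}, we randomise every level of this recursion, but with a different mask: we choose $Q$ at random with twice the necessary $X$-degree. By dimension counting, some nonzero polynomial $g$ of low degree vanishes on everything that the adversary reads (compare \cite{AW09}). Multiples of $g(X,q(X))$ are then invisible, so only a residue of $f$ leaks.

To hide $f$ from all such residues we commit to it as $W=Zf+r$, where $Z$ is fixed and $r$ is random of much smaller degree than $Z$. The rational function $W/Z$ approximates $f$ at infinity, and approximate equations can be checked by degree tests. A few extra equations let us round approximate solutions to exact polynomial ones.

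\subsection{From a constant fraction to almost all}

We spread the proof over blocks using an expander, as in \cite{AEL95}, and encode each block separately. A linear encoding gives Theorem~\ref{i2}. For Theorem~\ref{i1} we encode a block as the Hamming weight of a string modulo an integer. The resulting simulation fails so rarely that the simulator can afford to repair each failure by exhaustive search.

\section{Preliminaries}

Throughout, $n$ is the instance length. The functions $T\ge n$ and $N$ are computable in binary in time $\poly(n)$. A relation is in $\NTIME(T)$ if its witnesses have length at most $T$ and are checked in time $T$ by a multitape Turing machine.

\paragraph{Simulation.}
A simulator for a randomised oracle $\pi$ is a stateful algorithm that answers queries one at a time. It is \emph{exact for $b$ queries} if, for every adaptive strategy making at most $b$ queries, its answers have the same law as those of $\pi$. We assume that queries are distinct. Exact simulators compose. That is, if $\pi'$ is a randomised function of $\pi$ and can be simulated exactly from queries to any fixed $\pi$, then those queries may be answered by an exact simulator for $\pi$.

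\paragraph{Polynomials.}
The field $\F$ has characteristic two, and $P_d$ is the space of polynomials in $\F[X]$ of degree less than $d$. For an $\F_2$-subspace $U\subseteq\F$ let $q_U=\prod_{u\in U}(X+u)$. This polynomial is additive and has at most $\dim U+1$ terms. Both $\F$ and $q_U$ can be constructed in time $\polylog|\F|$. For rational functions we set $\deg(f/g)=\deg f-\deg g$, and $\deg0=-\infty$.

\begin{lemma}[{\cite{PS94}, in the form of \cite[Lemma 6.13]{BS08}}]\label{lem:ps}
There is a constant $c$ with the following property. Let $A,B\subseteq\F$, $d_1\le|A|/4$ and $d_2\le|B|/8$. Let $R,C\colon A\times B\to\F$, where each $R(\cdot,\beta)$ has degree $<d_1$ and each $C(\alpha,\cdot)$ has degree $<d_2$. If $R$ and $C$ differ at $\nu$ points, then some $Q$ with $\deg_XQ<d_1$ and $\deg_YQ<d_2$ differs from $R$ at no more than $c\nu$ points.
\end{lemma}

\paragraph{Expanders.}
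There are constants $d_0\ge3$ and $\lambda<1$ and, for every $M$, a $d_0$-regular multigraph on $M$ vertices whose walk operator has norm at most $\lambda$ on functions of mean zero. Neighbours can be computed in time $\polylog M$ (see \cite{Gol19}). We fix $\Delta=d_0+1$.

\subsection{Constraint systems}

\begin{definition}
A \emph{$(D,s)$-system} is a graph of maximum degree at most $D$ in which each vertex $v$ has a label $x_v\in\F_2^s$ and a constraint $\Phi_v$. The constraint is a list of equations of degree at most two over $\F_2$, with at most $s$ monomials in total, in the labels of the closed neighbourhood $\Gamma[v]$.
\end{definition}

Our systems are built from an instance of a fixed relation, and each witness specifies a distribution of \emph{honest} satisfying assignments. A system is \emph{explicit} if $\Gamma[v]$ and $\Phi_v$ can be computed from the instance and $v$ in time $\poly(n)$.

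\begin{definition}
A system with $N$ vertices is \emph{$\theta$-good} if both of the following hold.
\begin{enumerate}
\item On no-instances, every assignment violates more than $\theta N$ constraints.
\item On yes-instances, a simulator that has no witness is exact for $\theta N$ queries to the honest labels, whichever witness is used.
\end{enumerate}
\end{definition}

We call a transformation of systems \emph{local} if it has the following properties.
\begin{itemize}
\item It multiplies the number of vertices by a fixed constant.
\item A new neighbourhood and constraint can be computed from $O(1)$ old ones in time $\polylog N$.
\item The new honest assignment is sampled from the old one in time $\poly(N)$ with fair coins, and it determines the old one.
\item The new simulator answers $k$ queries using $O(k)$ queries to the old simulator. It also uses $\poly(k,\log N)$ steps on fair coins, and as many look-ups of old neighbourhoods and constraints.
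\end{itemize}
These properties will be evident from the constructions. The next lemma is routine and is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:sparse}
There is a constant $s_0$ such that every $\theta$-good $(s,s)$-system can be transformed into a $\theta/\poly(s)$-good $(3,s_0)$-system. The transformation is local, with factors $\poly(s)$ in place of the constants.
\end{lemma}

\section{Amplifying soundness and zero knowledge}

In this section we double $\theta$ without increasing the degree bound.

\begin{theorem}\label{thm:amp}
There are constants $K$ and $\theta_0>0$ such that, for each fixed $s$, a local transformation takes $\theta$-good $(\Delta,s)$-systems to $\min(2\theta,\theta_0)$-good $(\Delta,Ks)$-systems.
\end{theorem}

\subsection{The graph of walks}

Let $G$ be the graph of the given system, with $N$ vertices. Superimpose an expander and add loops to obtain a $D$-regular multigraph $\hat G$, where $D=\Delta+d_0$. Its walk operator $\mathsf M$ has norm at most a constant $\lambda_1<1$ on functions of mean zero. Number the edges leaving each vertex from $1$ to $D$. Neighbourhoods $\Gamma[v]$ always refer to $G$. We fix a constant $t$ later, and in this subsection the constants in $O(\cdot)$ do not depend on $t$.

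The \emph{nodes} of the new graph $H$ are the pairs $(\omega,l)$, where $\omega$ is a walk of length $4t$ in $\hat G$ and $l\in[4t]$. The \emph{cloud} of $v$ consists of the nodes whose walk starts at $v$. Place an expander on each cloud. Also join $(\omega,l)$ to its \emph{partner} $(\omega',l)$, where $\omega'$ traverses the first $l$ edges of $\omega$ backwards and then follows the remaining edge numbers of $\omega$. Taking partners is an involution, so $H$ has degree at most $\Delta$.

For a directed edge $e=(u,u')$ of $\hat G$, define a random path $P_e$ in $H$ as follows.
\begin{enumerate}
\item Choose $i,i'\in\{t,\dots,2t-1\}$ independently and uniformly. Choose a uniform walk $\omega$ whose $(i+1)$-th edge is $e$.
\item Let $h_e=(\omega,i+i'+1)$, and take the edge from $h_e$ to its partner.
\item Extend both ends by independent random walks of $\tau$ steps inside their clouds. Here $\tau=O(t)$ is large enough that such a walk ends within total variation distance $1/100$ of uniform.
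\end{enumerate}
The partner of $h_e$ is distributed as $h_{\bar e}$, where $\bar e$ is the reverse of $e$.

Define a distribution $\mu_u$ on nodes by taking a random walk from $u$, of uniform length in $\{t,\dots,2t-1\}$, and choosing a uniform node in the cloud of its endpoint. The pair of endpoints of $P_e$ is within distance $1/50$ of $\mu_u\times\mu_{u'}$.

Let $B_u$ be the union of the clouds of vertices within distance $2t$ of $u$ in $\hat G$. It contains $P_e$ for every $e$ leaving $u$. For a set $X$ of nodes put
\[\|X\|_u=\sum_{e\text{ leaving }u}\Pr[P_e\text{ meets }X].\]
This quantity is monotone and subadditive in $X$. Set $\eta=1/30$.

\begin{claim}\label{cl:giant}
If $\|Y\|_u\le3\eta$, then $H[B_u\setminus Y]$ has a connected component $C$ with $\mu_v(C)>1/2$ for every $v\in\Gamma[u]$.
\end{claim}
\begin{proof}
Let $e=(u,u')$. With probability at least $9/10$, both endpoints of $P_e$ lie in one component. Summing over components gives
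\[\sum_C\mu_u(C)\mu_{u'}(C)\ge\tfrac9{10}-\tfrac1{50}>\tfrac34 .\]
Hence some component $C$ has $\mu_u(C)>3/4$. It is unique, so it does not depend on $e$. If $\mu_{u'}(C)\le1/2$, the sum would be at most $1/2+1/4$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:sample}
There is a constant $C_1$ such that for every $t$ there is $\theta_0>0$ with the following property. If $X$ has density $\xi\le\theta_0$ in $H$, then $\|X\|_u>\eta$ for at most $C_1\xi N/t$ vertices $u$.
\end{lemma}
\begin{proof}
Norms of functions are $L^2$ norms for the uniform probability measure. Let $\mathsf R$ be the walk operator inside clouds, and let $\Pi$ be averaging over clouds. Put
\[F=\sum_{r=0}^{\tau}\mathsf R^r1_X=(\tau+1)\Pi1_X+g,\qquad\text{where }\|g\|\le\frac{\sqrt\xi}{1-\lambda}.\]
Let $a(e)=\E F(h_e)$, so that $\Pr[P_e\text{ meets }X]\le a(e)+a(\bar e)$. Let $\varphi$ be the indicator of $\{e:a(e)>\eta/2D\}$, and let $\beta=\E_e\varphi(e)$. At most $2\beta DN$ vertices have $\|X\|_u>\eta$. It therefore suffices to prove $\beta=O(\xi/t)$.

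For a uniform walk $\omega$ with edges $e_1,e_2,\dots$, let $J(\omega)=\frac1t\sum_{i=t}^{2t-1}\varphi(e_{i+1})$. For $i<j$, expansion gives $\E[\varphi(e_i)\varphi(e_j)]\le\beta^2+\lambda_1^{j-i-1}\beta$. Hence $\|J\|=O(\beta+\sqrt{\beta/t})$. For fixed $i$, the index $i+i'+1$ is uniform on $t$ of its $4t$ possible values. Therefore
\[\bigl|\E_e[\varphi(e)\,\E g(h_e)]\bigr|\le4\,\E_{\omega,l}\bigl[|g(\omega,l)|\,J(\omega)\bigr]=O\bigl(\sqrt\xi\,(\beta+\sqrt{\beta/t})\bigr).\]

Next, regard $\Pi1_X$ as a function on the vertices of $\hat G$. For $e$ leaving $u$ we have $\E(\Pi1_X)(h_e)=\E_i(\mathsf M^i\Pi1_X)(u)$. This function of $u$ is within $\lambda_1^t\sqrt\xi$ of the constant $\xi$ in norm. Combining the two estimates,
\[\frac{\eta\beta}{2D}\le\E_e[\varphi(e)a(e)]\le O\bigl(\sqrt\xi\,\beta+\sqrt{\xi\beta/t}\bigr)+(\tau+1)\bigl(\xi\beta+\lambda_1^t\sqrt{\xi\beta}\bigr).\]
If $\theta_0$ is small enough in terms of $t$, the terms linear in $\beta$ on the right total at most half the left side. Also $(\tau+1)\lambda_1^t=O(t^{-1/2})$. So $\beta=O(\sqrt{\xi\beta/t})$, as required.
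\end{proof}

\subsection{Proof of Theorem~\ref{thm:amp}}

Fix $t\ge2(\Delta+1)C_1$ and the corresponding $\theta_0$. Let $B_v^+=\bigcup_{u\in\Gamma[v]}B_u$, and define
\[\mathcal T_v=\{X\subseteq B_v^+:\ \|X\|_u\le\eta\text{ for all }u\in\Gamma[v]\}.\]

\begin{construction}
The new system has graph $H$. A satisfying assignment $x$ is encoded as follows.
\begin{enumerate}
\item For each $v$, choose uniform \emph{shares} $x_{v,X}\in\F_2^s$, for $X\in\mathcal T_v$, subject to $\sum_Xx_{v,X}=x_v$. Every node of $B_v^+\setminus X$ holds a copy of $x_{v,X}$.
\item For each $u$, view $\Phi_u$ as a quadratic map to $\F_2^s$ that must vanish. Substitute the sums of shares and expand, to obtain a formal identity $\Phi_u=\sum_\alpha z_\alpha$. Here $\alpha$ ranges over pairs of shares $(x_{v,X},x_{v',X'})$ with $v,v'\in\Gamma[u]$, and $z_\alpha$ has degree at most two in these two shares alone. Write $X_\alpha=X\cup X'$.
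\item For each $u$, choose $r_{\alpha\beta}=r_{\beta\alpha}\in\F_2^s$, for its indices $\alpha\ne\beta$, uniformly subject to
\begin{equation}\label{eq:flow}
\sum_{\beta\ne\alpha}r_{\alpha\beta}=z_\alpha\qquad\text{for every }\alpha.
\end{equation}
Every node of $B_u\setminus X_\alpha$ holds $r_{\alpha\beta}$ for all $\beta$, and checks equation \eqref{eq:flow} for $\alpha$. It already holds the two shares on which $z_\alpha$ depends.
\item Every node also checks that it agrees with each neighbour on all values that both hold.
\end{enumerate}
\end{construction}

On a connected graph, edge values over $\F_2$ with prescribed sums at the vertices exist exactly when those sums total zero. So \eqref{eq:flow} is solvable, because $\sum_\alpha z_\alpha=0$. As $t$ is constant, the labels and constraints have size at most $Ks$ for a constant $K$. Let $\theta'=\min(2\theta,\theta_0)$.

\paragraph{Soundness.}
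Take an assignment whose set $Y$ of violated nodes has density at most $\theta'$. The copies of $x_{v,X}$ are constant on each component of $H[B_v^+\setminus(X\cup Y)]$. Decode $x_{v,X}$ as its value on the component of $\mu_v$-measure greater than $1/2$, or as $0$ if there is none. Let $x_v$ be the sum of its decoded shares.

Suppose that $\|Y\|_u\le\eta$. For each index $\alpha$ of $u$, apply Claim~\ref{cl:giant} to $X_\alpha\cup Y$ to obtain a component $C_\alpha$. It is connected, and $\mu_v(C_\alpha)>1/2$ for all $v\in\Gamma[u]$. Its nodes therefore hold the decoded values of the two shares in $\alpha$. They also agree on values $r_{\alpha\beta}$ that satisfy \eqref{eq:flow} for $\alpha$.

Any two components $C_\alpha$ and $C_\beta$ intersect, since both have $\mu_u$-measure greater than $1/2$. So they agree on $r_{\alpha\beta}$. Summing \eqref{eq:flow} over $\alpha$ now gives $\Phi_u(x)=0$. By Lemma~\ref{lem:sample}, $x$ violates at most $C_1\theta'N/t\le\theta N$ constraints. This is impossible on a no-instance.

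\paragraph{Zero knowledge.}
Let $S$ be the set of nodes queried so far, including the current query. While $X=S\cap B_v^+$ belongs to $\mathcal T_v$, no queried node holds $x_{v,X}$. The shares of $x_v$ that have been seen are then independent and uniform, and the simulator samples them so. When $S\cap B_v^+$ first leaves $\mathcal T_v$, the simulator queries $x_v$. It then samples the remaining shares conditioned on their sum. By Lemma~\ref{lem:sample}, this happens for at most $(\Delta+1)C_1\theta'N/t\le\theta N$ vertices $v$.

When a queried node is the first to check an index $\alpha$, the simulator knows $z_\alpha$. It samples those $r_{\alpha\beta}$ that are still undetermined, uniformly subject to \eqref{eq:flow} for $\alpha$. To see that this is exact, consider any values that satisfy the equations handled so far. The unhandled indices form a complete graph whose remaining prescribed sums total zero. So the values extend to a solution of \eqref{eq:flow}, in a number of ways that does not depend on them. \qed

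\section{A locally simulatable Reed--Solomon encoding}

In this section we randomise the proof of proximity of \cite{BS08}. The simulator follows the constraint-detection approach of \cite{BCFGRS17,GOS24}, but it asks for residues of the message in place of entries.

\begin{theorem}\label{thm:rs}
Let $|\F|=2^\ell$ with $\ell$ large, and let $d=|\F|/16$. There is a linear randomised encoding $\Enc$ of $P_d$ by $|\F|\poly(\ell)$ field elements, of which $|\F|$ are called the \emph{table}. It comes with explicit linear tests. Each test reads $\poly(\ell)$ positions, each position is read by $O(\log\ell)$ tests, and the following hold.
\begin{enumerate}
\item $\Enc(f)$ passes every test, and its table is the evaluation of $f$ on $\F$.
\item If a word fails $\nu$ tests, then its table differs in at most $\nu\poly(\ell)$ places from a polynomial of degree less than $(1+\ell^{-2})d$.
\item Any $k\le d/2$ adaptive queries to $\Enc(f)$ can be simulated exactly in time $\poly(k,\ell)$. The simulator requests only $f\bmod G_1,\dots,f\bmod G_k$, for monic polynomials $G_1\mid G_2\mid\cdots$ with $\deg G_i\le i$.
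\end{enumerate}
\end{theorem}

\begin{construction}
Let $\ell_0=\lceil4\log_2\ell\rceil+16$. For a subspace $L\subseteq\F$ of dimension $i$, we define an encoding $\Enc_L$ of $P_d$, where now $d=|L|/16$. Its table is indexed by $L$. We take $\Enc=\Enc_\F$.

If $i\le\ell_0$, output $f|_L$, with a single test that its degree is less than $d$. Otherwise proceed as follows.
\begin{enumerate}
\item Let $h=2^{\lfloor i/2\rfloor}$. Choose subspaces $L_0\subset L_1\subset L$ of sizes $h$ and $16h$. Put $q=q_{L_0}$ and $B=q(L)$. For each $\beta\in B$, choose a subspace $L^\beta\subseteq L$ of size $32h$ containing $L_1$ and $L\cap q^{-1}(\beta)$.
\item Let $\mathcal Q$ be the span of the monomials $X^aY^b$ with $a<2h$ and $a+hb<d$. Sample $Q\in\mathcal Q$ uniformly subject to $Q(X,q(X))=f$.
\item With independent coins, output the \emph{rows} $\Enc_{L^\beta}(Q(\cdot,\beta))$ for $\beta\in B$ and the \emph{columns} $\Enc_B(Q(\alpha,\cdot))$ for $\alpha\in L_1$. We call these the children.
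\item The table entry at $x\in L$ is the table entry of row $q(x)$ at $x$. The tests are those of the children, together with an equality test between the row and column tables at each point of $L_1\times B$.
\end{enumerate}
\end{construction}

Expanding $f$ in base $q$ gives a unique admissible $Q_f$ with $\deg_XQ_f<h$, so Step 2 is possible. The recursion has depth $O(\log\ell)$, and each level multiplies the ratio of length to $|L|$ by at most $48$. All subspaces are chosen canonically by linear algebra. Positions and tests are named by paths in the recursion, so their incidences can be computed in time $\poly(\ell)$. Item 1 is immediate.

\subsection{Soundness}

Let $\sigma_i=64\sum_{\ell_0<r\le i}2^{-r/2}$, which is at most $\ell^{-2}$. We show by induction that the table is within $C\nu$ places of a polynomial of degree less than $(1+\sigma_i)d$. The factor $C$ is $2^{\ell_0}$ at the leaves and grows by a constant factor per level. This gives Item 2.

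Suppose that the children have factor $C'$. Correct their tables to polynomials, making at most $C'\nu$ changes. The rows then have degree less than $4h$, and the columns have degree less than $(1+\sigma_{i-1})d/h\le|B|/8$. They disagree on at most $(C'+1)\nu$ points of $L_1\times B$. Lemma~\ref{lem:ps} gives $Q^*$ with these degree bounds that differs from the corrected rows on at most $c(C'+1)\nu$ points of $L_1\times B$.

A corrected row that is not equal to $Q^*(\cdot,\beta)$ accounts for at least $12h$ of these points, and for only $h$ entries of the table. So the table is within $C'\nu+c(C'+1)\nu$ places of $Q^*(X,q(X))$. This polynomial has degree less than $4h+(1+\sigma_{i-1})d\le(1+\sigma_i)d$.

\subsection{Simulation}

Let $S$ be a set of positions. Call $f\in P_d$ \emph{invisible} if $\Enc_L(f)|_S=0$ for some choice of coins. Call a monic $G$ \emph{sufficient for $S$} if all its multiples in $P_d$ are invisible. By linearity, $\Enc_L(f)|_S$ is then uniform on an affine space that depends only on $f\bmod G$.

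\begin{lemma}\label{lem:locate}
In time $\poly(|S|,\ell)$ one can compute a sufficient $G$ with $\deg G\le|S|$, together with a basis for the space $\Lambda$ of all possible pairs $(f\bmod G,\ \Enc_L(f)|_S)$.
\end{lemma}
\begin{proof}
At a leaf take $G=\prod_{x\in S}(X+x)$ and compute $\Lambda$ directly. Otherwise, recurse on the rows and columns that meet $S$, obtaining polynomials $G_\beta$ and $G'_\alpha$. Consider the ring homomorphism
\[\psi\colon\F[X,Y]\to\mathcal A=\prod_\beta\F[X]/(G_\beta)\times\prod_\alpha\F[Y]/(G'_\alpha)\]
that restricts to each of these rows and columns and then reduces. We have $k:=\dim\mathcal A\le|S|$.

There are $k+1$ monomials $X^aY^b$ with $a<h$ and $a+hb\le k$. So some nonzero combination $g$ of them has $\psi(g)=0$. The polynomials $X^aq^b$ have distinct degrees. Hence $G=g(X,q(X))$ is nonzero and has degree at most $k$, and we scale it to be monic.

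Let $f=Gu\in P_d$ be nonzero. The polynomial $Q=g\,Q_u$ has $X$-degree less than $2h$, and its monomials satisfy $a+hb\le\deg G+\deg u<d$. So it is an admissible choice for $f$. Since $\psi(Q)=0$, the input of each child is invisible on its part of $S$. Hence $f$ is invisible.

To find $\Lambda$, first compute the image of $\mathcal Q$ under $Q\mapsto(Q(X,q)\bmod G,\psi(Q))$. This map is a homomorphism into an algebra of dimension at most $2k$. The exponents defining $\mathcal Q$ are closed downwards. So, by Cayley--Hamilton, the monomials of $\mathcal Q$ with $a,b<2k$ already span the image. Composing this image with the children's spaces $\Lambda$ is linear algebra in dimension $O(|S|)$. The recursion visits $O(|S|\log\ell)$ encodings in all.
\end{proof}

\begin{proof}[Proof of Item 3]
Suppose that $G$ and $G'$ are sufficient for $S$ and have degree at most $d/2$. Every multiple of $\gcd(G,G')$ in $P_d$ can be written as $aG+a'G'$ with $\deg a<\deg G'$. Both summands then lie in $P_d$, so the gcd is sufficient.

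It follows that, for $|S|\le d/2$, the sufficient polynomial $G_S$ of least degree divides every sufficient polynomial of degree at most $d/2$. In particular, $G_S\mid G_{S'}$ when $S\subseteq S'$ and $|S'|\le d/2$.

Given $(G,\Lambda)$ from Lemma~\ref{lem:locate}, the polynomial $G_S$ generates the ideal
\[\{f\in\F[X]/(G):\ (X^af,0)\in\Lambda\text{ for all }0\le a<\deg G\},\]
so it can be computed by linear algebra. After each query, the simulator requests $f_0=f\bmod G_S$ for the current set $S$. The true view is uniform on $\{y:(f_0,y)\in\Lambda\}$. The simulator samples the new answer from this affine space, conditioned on the previous answers.
\end{proof}

\section{Commitments to polynomials}

In this section we use Theorem~\ref{thm:rs} to prove statements about hidden vectors. We obtain an initial system and a way to shorten labels.

\begin{theorem}\label{thm:inner}
\begin{enumerate}
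\item[(a)] Fix a relation in $\NTIME(T)$. For every $\kappa$ with $\log_2T+O(1)\le\kappa\le\poly(n)$, it has an explicit $1/\poly(\kappa)$-good $(3,s_0)$-system with $2^\kappa\poly(\kappa)$ vertices. The honest assignment is sampled in time $\poly(2^\kappa)$ and determines the witness. The simulator answers $k$ queries in time $\poly(n,k)$.
\item[(b)] For each fixed large $s$, a local transformation takes $\theta$-good $(\Delta,s)$-systems to $\theta/\polylog s$-good $(3,s_0)$-systems.
\end{enumerate}
The exponents in $\poly(\kappa)$ and $\polylog s$ are absolute constants.
\end{theorem}

We first put the statements in a common form. A \emph{cube system} of dimension $j$ and size $p$ has at most $p$ unknown functions $z_a\colon\F_2^j\to\F_2$ and at most $p$ equations, each of one of the forms
\[z_a=z_bz_c,\qquad z_a=z_b+z_c,\qquad z_a=z_b(\cdot+e_i),\qquad z_a=\chi.\]
Here $\chi$ is the constant $1$, a coordinate function, or a function given by a list of its support. The next lemma is a standard use of sorting and routing networks, and is proved in Appendix~\ref{app}.

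\begin{lemma}\label{lem:cube}
\begin{enumerate}
\item[(a)] An instance of a relation in $\NTIME(T)$ reduces in time $\poly(n)$ to the solvability of a cube system with $2^j=O(T)$ and $p=\poly(j)$. A witness yields, in time $\poly(T)$, a solution that determines it.
\item[(b)] Each constraint $\Phi_v$ of a $(\Delta,s)$-system has a cube system with $2^j=O(s)$ and $p=O(j)$, with one designated unknown for each vertex of $\Gamma[v]$. Values of these unknowns extend to a solution if and only if their first $s$ entries satisfy $\Phi_v$.
\end{enumerate}
\end{lemma}

\subsection{Rounding rational functions}

Fix a large $\kappa>j$ and put $m=2^\kappa$. Let $d$ be the least power of two that is at least $16(\kappa+2)m$, and let $|\F|=2^\ell=16d$. Since $\kappa$ is large, $\ell^{-2}d\le m/2$.

Choose $\F_2$-independent elements $u_1,\dots,u_{\kappa+1}\in\F$, with span $V$. For $i\le\kappa$ define two polynomials.
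\begin{itemize}
\item $p_i$ is the subspace polynomial of $\langle u_1,\dots,u_{i-1}\rangle$. It has degree $2^{i-1}$.
\item $y_i$ is the subspace polynomial of $\langle u_{i'}:i'\ne i\rangle$. It has degree $m$.
\end{itemize}
Scale both to take the value $1$ at $u_i$. On $\F(X)$ define
\[D_if=f(X+u_i)+f(X),\qquad A_if=f+(y_i+p_i)D_if.\]
The \emph{rounding equations} for $f_0$, in further unknowns $f_1,\dots,f_\kappa$, are
\begin{equation}\label{eq:round}
f_i+A_if_{i-1}=0\quad(i\in[\kappa]),\qquad D_{\kappa+1}f_\kappa=0.
\end{equation}

\begin{lemma}\label{lem:round}
\begin{enumerate}
\item[(a)] If $f_0\in P_m$, then \eqref{eq:round} has a solution in polynomials of degree at most $(\kappa+1)m$.
\item[(b)] Suppose that $f_0,\dots,f_\kappa\in\F(X)$, and that every left side in \eqref{eq:round} has degree at most $-(\kappa+2)m$. Then $f_0=w+\delta$ for a polynomial $w$ and some $\delta$ with $\deg\delta<-m$.
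\end{enumerate}
\end{lemma}
\begin{proof}
Both $y_i+p_i$ and $D_if$ are invariant under translation by $u_i$, so $A_i$ is an involution. It raises degrees by at most $m$, fixes $1$, and sends $p_i$ to $y_i$. It also commutes with multiplication by $u_i$-invariant functions, which include $y_{i'}$ for $i'<i$ and $p_{i'}$ for $i'>i$. Hence $A=A_\kappa\cdots A_1$ satisfies
\[A(p^I)=y^I\quad\text{for all }I\subseteq[\kappa],\qquad\text{where }p^I=\prod_{i\in I}p_i,\quad y^I=\prod_{i\in I}y_i.\]
The $p^I$ have degrees $0,\dots,m-1$, so they form a basis of $P_m$ (the basis of \cite{LCH14}). Each $y^I$ is $u_{\kappa+1}$-invariant. This proves (a).

For (b), consider the field $\mathbb K=\F(q_V)$. It has index $2m$ in $\F(X)$, and $A$ is a $\mathbb K$-linear bijection. The $u_{\kappa+1}$-invariant functions form a subfield of index two, which therefore has dimension $m$ over $\mathbb K$. The $p^I$ are independent over $\mathbb K$, since their degrees are distinct modulo $2m$. So the $y^I$ form a $\mathbb K$-basis of that subfield.

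The function $g_\kappa=f_\kappa+(X/u_{\kappa+1})D_{\kappa+1}f_\kappa$ is $u_{\kappa+1}$-invariant. Put $g_{i-1}=A_ig_i$. Then $g_0=A^{-1}g_\kappa=\sum_Ic_Ip^I$ with $c_I\in\mathbb K$. Each $c_I$ is a polynomial in $q_V$ plus a function of degree at most $-2m$. So $g_0$ is a polynomial plus a function of degree less than $-m$.

Finally, $\deg(f_\kappa+g_\kappa)\le1-(\kappa+2)m$, and
\[f_{i-1}+g_{i-1}=A_i\bigl((f_i+A_if_{i-1})+(f_i+g_i)\bigr).\]
Descending on $i$ gives $\deg(f_0+g_0)\le1-2m<-m$.
\end{proof}

\subsection{Proving a cube system}

Identify $\F_2^j$ with $U=\langle u_1,\dots,u_j\rangle$. Replace each $z_a$ by a polynomial unknown $w_a$, and each $\chi$ by its interpolant of degree less than $2^j$. Add the equations $w_a^2=w_a$. Require each equation to hold on $U$, by setting the difference of its two sides equal to $q_Uw'$ for a fresh unknown $w'$. We call all of these the \emph{main} unknowns and equations.

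A solution of the cube system gives a solution of the main equations in $P_{m/2}$. Conversely, any polynomial solution restricts on $U$ to a solution of the cube system.

Now add rounding equations for every main unknown. There are $O(p\kappa)$ equations $\Phi=0$ in all. Each term in them has one of three forms:
\begin{itemize}
\item a product of two main unknowns;
\item a fixed polynomial of degree at most $m$;
\item such a fixed polynomial times an unknown or a translate of an unknown.
\end{itemize}
The fixed polynomials have arithmetic circuits of size polynomial in $\kappa$ and the description of the cube system. Indeed, the interpolant of a coordinate function is a scaled subspace polynomial. The interpolant of a point $u$ is a scalar multiple of $q_U(X+u)/(X+u)$, which is a combination of $j+1$ powers of $X+u$.

\begin{construction}\label{con:commit}
Let $Z$ be the power of $q_V$ of degree $3d/4$. It is invariant under translation by $V$. Given a solution, the prover outputs independent encodings $\Enc$ of the following polynomials.
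\begin{enumerate}
\item For each unknown $f$, the \emph{commitment} $W=Zf+r$, for a fresh uniform $r\in P_{d/8}$.
\item For each main unknown, the polynomial $X^{d/4-m/2}W$.
\item For each equation $\Phi=0$, the polynomial $Z^2\Phi(W/Z)$, in which every unknown is replaced by its commitment divided by $Z$.
\end{enumerate}
The tests are those of Theorem~\ref{thm:rs}, together with the following. At each point of $\F$, we test that each table in Items 2 and 3 has the value prescribed by the tables of the commitments.
\end{construction}

All the encoded polynomials lie in $P_d$. In Item 3, the terms without a factor $r$ cancel, and the others have degree less than $3d/4+m+d/8<d$. We regard the symbols and the tests as the two sides of a bipartite graph. This is a $(\poly(p\kappa),\poly(p\kappa))$-system with $m\poly(p\kappa)$ vertices.

\begin{lemma}\label{lem:commit}
For some $\mu=m/\poly(\kappa)$ with $\mu\le m/(\Delta+1)$, the following hold.
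\begin{enumerate}
\item[(a)] If at most $\mu$ tests fail, then the cube system has a solution. Each of its unknowns is decoded from the table of its own commitment alone.
\item[(b)] Any $k\le m$ queries can be simulated exactly without a solution, in time polynomial in $k$, $\kappa$ and the description of the cube system.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Choose $\mu$ so that, by Theorem~\ref{thm:rs}, every table is within $d$ places of a polynomial of degree less than $d+m/2$. This polynomial is unique. Each pointwise test reads at most five table entries. So the decoded polynomials satisfy each identity at $16d-5d-\mu$ points or more. The identities have degree less than $3d$, so they hold exactly.

Item 3 of the construction now gives
\[\deg\Phi(W/Z)<d+m/2-3d/2\le-(\kappa+2)m\]
for every equation. Item 2 gives $\deg(W/Z)<m$ for every main unknown. By Lemma~\ref{lem:round}(b), each main $W/Z$ equals $w+\delta$ with $w\in P_m$ and $\deg\delta<-m$.

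Dropping the terms $\delta$ changes the left side of a main equation by a function of negative degree. So $\Phi(w)$ is a polynomial of negative degree, which means that it is zero. The polynomial parts $w$ therefore solve the main equations.

(b) Run the simulator of Theorem~\ref{thm:rs} for each encoding. An encoded polynomial involves at most one nonzero translation $u_i$. Its residue modulo $G$ can be computed from the commitments modulo $G(X)$ and $G(X+u_i)$. The moduli requested by one encoding form a divisibility chain. So, after $k$ queries, the least common multiple of the moduli requested for any one commitment has degree at most $2k\le d/8$.

Modulo such polynomials, the commitments are independent and uniform. Whenever a modulus grows, the simulator chooses the new residue uniformly subject to the old one.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:inner}}

For (a), apply Construction~\ref{con:commit} to the cube system of Lemma~\ref{lem:cube}(a). The result is $1/\poly(\kappa)$-good by Lemma~\ref{lem:commit}. Then apply Lemma~\ref{lem:sparse}.

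For (b), take $\kappa=j+O(1)$, with the same parameters for all vertices. Give each vertex $v$ a \emph{block} that contains Construction~\ref{con:commit} for the cube system of $\Phi_v$. The honest solution is a fixed function of the labels in $\Gamma[v]$, which are padded with zeros. We make one change. The commitment to $x_u$ and its encoding are sampled once, stored in the block of $u$, and used by the blocks of all $v\in\Gamma[u]$. Pad every block to the same number $M=m\polylog s$ of vertices.

\paragraph{Soundness.}
Decode each $x_u$ from its commitment, choosing it arbitrarily if decoding fails. By Lemma~\ref{lem:commit}(a), $\Phi_v$ holds unless the blocks of $\Gamma[v]$ contain more than $\mu$ failed tests. So $\nu$ failed tests leave at most $(\Delta+1)\nu/\mu$ old constraints violated.

\paragraph{Zero knowledge.}
Simulate each block as in Lemma~\ref{lem:commit}(b) until it receives more than $\mu$ queries. When this happens to the block of $v$, query the labels in $\Gamma[v]$. Sample in full every commitment that this block uses, conditioned on the residues already chosen. Then sample the encodings in the block, conditioned on the answers already given. Both steps choose a uniform point of an affine space.

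A commitment that has not been sampled in full is used by at most $\Delta+1$ blocks, each of which has received at most $\mu$ queries. Its modulus has degree at most $2(\Delta+1)\mu\le d/8$, so its residue is still uniform. Thus the simulation is exact, and $k$ queries cost at most $(\Delta+1)k/\mu$ old labels.

The new system is therefore $\frac{\mu}{(\Delta+1)M}\theta$-good, and $M/\mu=\polylog s$. Its degree, labels and constraints have size $\polylog s$, so Lemma~\ref{lem:sparse} completes the proof. \qed

\section{ZKPCP for $\NTIME(T)$}

In this section we assemble the PCPs and show that their query bounds are optimal.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Fix a relation in $\NTIME(T)$, a constant $\eps>0$ and a prime power $q$. There is a constant $c$ such that the following hold whenever $N\ge c\,T\log^CT$.
\begin{enumerate}
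\item[(a)] The language of the relation has a binary PZK-PCP of length $N$ with query bound $(1-\eps)N$. The simulator answers $k$ queries in expected time $\poly(n,k)$.
\item[(b)] The relation has a PZK-PCP of length $N$ over $\F_q$ with query bound $(1-1/q-\eps)N$, in which the honest proof determines the witness. Given fair coins and uniform elements of $\F_q$, the prover runs in time $\poly(N)$ and the simulator answers $k$ queries in time $\poly(n,k)$.
\end{enumerate}
Both verifiers are non-adaptive, run in time $\poly(n)$, and make $O_{\eps,q}(1)$ queries.
\end{theorem}

\subsection{Zero-knowledge PCPs}

\begin{definition}
A \emph{PCP} consists of a randomised prover and a verifier with oracle access to the proof. For a language, the prover receives the instance. For a relation, it also receives a witness. Honest proofs are accepted with probability $1$. On no-instances, every proof is accepted with probability at most $1/2$.

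It is a \emph{PZK-PCP with query bound $b$} if a simulator that receives only the instance is exact for $b$ queries to the honest proof. This must hold for every yes-instance and, for a relation, for every witness.
\end{definition}

Running a malicious verifier against this simulator reproduces its entire view, including its coins.

\subsection{A constant fraction}

\begin{proposition}\label{prop:const}
There is an absolute constant $\rho>0$ such that, for every $M$ with $T\polylog T\le M\le2^{\poly(n)}$, the relation has a binary PZK-PCP of length $M$ with $O(1)$ queries and query bound $\rho M$. It has the efficiency stated in Theorem~\ref{thm:main}(b), on fair coins, and the honest proof determines the witness.
\end{proposition}
\begin{proof}
Start from a $\theta$-good $(3,s_0)$-system. Apply Theorem~\ref{thm:amp} $i$ times, and then apply Theorem~\ref{thm:inner}(b) with $s=K^is_0$. The result is a $(3,s_0)$-system that is $\min(2^i\theta,\theta_0)/\poly(i)$-good. For a large enough constant $i$, it is $\min(2\theta,\theta_1)$-good for a constant $\theta_1>0$. Call this a \emph{round}. A round is local, and it multiplies the number of vertices by a constant $K_1$.

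Pad the system of Theorem~\ref{thm:inner}(a) with isolated vertices. For suitable constants $c'$ and $C'$, of which $C'$ is absolute, it then has exactly $c'2^\kappa\kappa^{C'}$ vertices and is $(c'\kappa^{C'})^{-2}$-good. After $r=\lceil2\log_2(c'\kappa^{C'})\rceil$ rounds it is $\theta_1$-good, and it has
\[N_\kappa=c'2^\kappa\kappa^{C'}K_1^r=2^\kappa\poly(\kappa)\]
vertices. The ratio $N_{\kappa+1}/N_\kappa$ is bounded by an absolute constant.

Choose the largest $\kappa$ with $s_0N_\kappa\le M$, so that $N_\kappa=\Omega(M)$. The proof lists the labels and is padded with zeros. The verifier checks $O(1/\theta_1)$ random constraints.

By locality, one constraint can be computed in time $2^{O(r)}\poly(n)=\poly(n)$. Likewise, $k$ queries cause at most $2^{O(r)}k$ queries at any level, so the simulation takes time $\poly(n,k)$. The prover and the simulator only ever sample uniform points of affine spaces over $\F_2$.
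\end{proof}

\begin{lemma}\label{lem:spread}
For every $\eps>0$ there is a constant $D$ such that Proposition~\ref{prop:const} holds over the alphabet $\F_q^D$, with $O(D)$ queries and query bound $(1-\eps)M$. The prover and the simulator also use uniform elements of $\F_q$.
\end{lemma}
\begin{proof}
By powering, take a $D$-regular expander on $[M]$ whose second eigenvalue $\lambda'$, in absolute value, satisfies $\lambda'^2\le\rho\eps$. Split bit $i$ of the proof into $D$ random additive shares over $\F_q$, and send one along each edge leaving $i$. The new symbol at $i'$ lists the $D$ shares that it receives. The verifier reconstructs the bits that it needs, rejecting if a sum is not $0$ or $1$.

The simulator answers with uniform shares, and it queries a bit only when the last share of that bit is read. Let $I$ be the set of unread symbols, and let $J$ be the set of queried bits. No edge joins $I$ to $J$, so the expander mixing lemma gives $|I||J|\le\lambda'^2M^2$. Since $|I|\ge\eps M$, we have $|J|\le\rho M$.
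\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

In both parts we take the PCP of Lemma~\ref{lem:spread}, of length $M=\lfloor N/B\rfloor$, and call it the \emph{outer} proof. We encode each of its symbols $\sigma$ independently by a block of constant length $B$, and pad the result to length $N$. The verifier reads and decodes whole blocks, so completeness and soundness are inherited. We prove zero knowledge with $O(\eps)$ in place of $\eps$.

\paragraph{Part (b).}
Let $B=q^D$. The block is a uniform function $y\colon\F_q^D\to\F_q$ subject to $\sum_zy(z)\,z=\sigma$. The coefficients of a nonzero combination of these $D$ equations form a nonzero linear function of $z$. Such a function has weight $(1-1/q)B$. So any fewer than $(1-1/q)B$ entries of $y$ are uniform.

The simulator answers uniformly until a block reaches that many queries. It then obtains $\sigma$ and completes the block conditionally. With $(1-\eps)(1-1/q)MB$ queries, at most $(1-\eps)M$ outer symbols are needed.

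\paragraph{Part (a).}
The prover uses the lexicographically first witness. Take $q=2$ and regard $\sigma$ as a residue modulo $R=2^D$. The block is a uniform string in $\{0,1\}^B$ whose weight is $\sigma$ modulo $R$.

By Fourier inversion on $\mathbb Z_R$, a sum of at least $\eps B$ fair bits takes each residue with probability $(1\pm\delta)/R$, for any $\delta\ge R\cos(\pi/R)^{\eps B}$. Fix such a $\delta=2^{-\Omega(B)}$ that is a power of two.

Consider any of the first $(1-\eps)B$ queries to a block. Given $\sigma$ and the earlier answers, the answer is $1$ with probability $(1\pm\delta)/2$. Its law is therefore a mixture of a fair bit, with weight $1-\delta$, and a residual law that depends on $\sigma$ and the earlier answers.

The simulator attaches to each position an independent \emph{alarm} of probability $\delta$, which it samples lazily. It \emph{opens} a block, by querying $\sigma$, as soon as an alarm is hit there or the block receives more than $(1-\eps)B$ queries. It answers as follows.
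\begin{itemize}
\item In an unopened block, it returns a fair bit.
\item If an alarm opens the block within its first $(1-\eps)B$ queries, it answers that query from the residual law.
\item In all other cases, it uses the true conditional law.
\end{itemize}
Every answer has the correct conditional law, so this is exact given the outer proof. The probabilities are rationals of constant size, and they are sampled in constant expected time.

Suppose that at most $(1-\eps)(1-2\eps)MB$ queries are made. Then at most $(1-2\eps)M$ blocks are opened because of their query count. So the simulator of Lemma~\ref{lem:spread} can supply all the outer symbols, unless more than $\eps M$ of the $MB$ alarms are set. For a large enough constant $B$, this event $\mathcal E$ has probability at most
\[(eB\delta/\eps)^{\eps M}\le2^{-(D+2)M}.\]

If the outer simulator runs out of queries, we find the first witness by exhaustive search, in time $2^M\poly(M)$. We run the outer prover repeatedly until its output agrees with the symbols supplied so far, and use that output from then on. This samples the true conditional law, so the whole simulation is exact.

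It remains to bound the cost of this step. Fix the adversary's coins and the coins used above to simulate the blocks, including all the alarms. These determine whether $\mathcal E$ holds, and the outer queries then follow a deterministic decision tree. A transcript of probability $p$ costs $1/p$ runs in expectation, and there are at most $2^{DM}$ transcripts. So the expected number of runs is at most $2^{DM}$. The total expected cost is at most
\[2^{-(D+2)M}\,(2^M+2^{DM})\poly(M)=O(1).\]
This completes the proof. \qed

\subsection{Optimality}

Part (a) below refines the usual observation that $b<N$ (see \cite{PF26}). Part (b) is a form of the bound of Dodis, Sahai and Smith \cite{DSS01} for perfect all-or-nothing transforms. We include a proof for completeness.

\begin{proposition}\label{prop:lower}
Consider a PZK-PCP of length $N$ with query bound $b$, over an alphabet of size $q$, whose verifier makes $Q$ non-adaptive queries.
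\begin{enumerate}
\item[(a)] Suppose that $N$, the verifier's time and the simulator's expected time are polynomial. If $b\ge(1-\frac1{4Q})N$, then the language is in $\mathsf{BPP}$.
\item[(b)] Suppose that some instance has $R\ge2$ witnesses whose honest proofs have pairwise disjoint supports. Then $b+1\le\frac{R}{R-1}(1-\frac1q)N$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Simulate a uniformly random set of $b$ positions, fill in the rest arbitrarily, and run the verifier. Reject if the simulator exceeds $100$ times its expected time bound. No-instances are accepted with probability at most $1/2$. The verifier reads an unsimulated position with probability at most $Q(N-b)/N\le1/4$. So yes-instances are accepted with probability at least $3/4-1/100$.

(b) Let $f_1,\dots,f_R$ be the probability mass functions of the honest proofs. They are nonnegative and pairwise orthogonal. Let $\mathsf A$ be the adjacency operator of the Hamming graph, whose eigenvalue on Fourier level $i$ is $(q-1)N-qi$. The compression of $\mathsf A$ to the span of the $f_a$ has trace $\sum_a\langle f_a,\mathsf Af_a\rangle/\|f_a\|^2\ge0$.

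By zero knowledge, each difference $f_a-f_1$ is orthogonal to all functions of $b$ coordinates. So the differences span a space of dimension $R-1$ that lies in levels $b+1$ and above. Hence
\[0\le(q-1)N+(R-1)\bigl((q-1)N-q(b+1)\bigr),\]
which rearranges to the claim.
\end{proof}

\appendix
\section{Deferred proofs}\label{app}

\subsection{Proof of Lemma~\ref{lem:sparse}}

Replace each vertex $v$ by a gadget of $\poly(s)$ vertices, each holding one bit. The gadget contains the bits of $x_v$, binary trees that copy these bits, and a fan-in-two formula that evaluates $\Phi_v$ on copies of the labels in $\Gamma[v]$. Each vertex checks that its bit is computed correctly, and the output vertex also checks that the formula accepts. Pad the gadgets to equal size.

The new graph has degree at most three. The constraint $\Phi_v$ holds unless a new constraint is violated in a gadget of $\Gamma[v]$. Each new label is a function of at most $s+1$ old labels. So both conditions for being good lose only a factor $\poly(s)$. \qed

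\subsection{Proof of Lemma~\ref{lem:cube}}

Think of a cube system as $2^j$ processors. Each knows its address, guesses bits, and applies a common Boolean circuit to them. The expression $z+c\cdot(z+z(\cdot+e_i))$ performs a conditional exchange with the neighbour in direction $i$.

(a) Take a nondeterministic machine that guesses an instance and a witness onto its tapes, checks them, and idles until time $2^j=O(T)$. Processor $a$ guesses the record of step $a$: the time, the transition, the head positions, and the symbols read and written. A constant number of listed functions, each of support $O(n)$, force the first steps to write the given instance.

Moving every record from address $a$ to $a+1$ takes $j$ conditional exchanges: from the highest address bit down, flip the bit if all lower bits are $1$. So we can check that consecutive records are consistent, that the first is initial, and that the last accepts.

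For each tape, sort the records by head position and then by time. Batcher's sorter \cite{Bat68} does this in $O(j^2)$ rounds of comparisons, each along one direction of the cube. Comparing consecutive records then checks that every symbol read is the one last written in that cell, or blank on a first visit. The total size is $\poly(j)$.

(b) Compute $\Phi_v$ by a NAND circuit of size $O(s)$ and fan-out at most two. Place its gates at distinct points of the cube, and let one unknown hold their values. The function listing the left inputs of the gates is a sum of $O(1)$ terms $\chi\cdot(z\circ\pi)$. Here $z$ is that unknown or a designated one, $\pi$ is a fixed permutation, and $\chi$ is a listed function. The same holds for the right inputs.

By Bene\v s's theorem \cite{Ben64}, every permutation of $\F_2^j$ is a product of $2j-1$ layers of fixed exchanges, each along one direction. So $O(j)$ equations compute all the inputs, and $O(1)$ more check the gates and the output. \qed

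\begin{thebibliography}{BCFGRS17}\small
\bibitem[AEL95]{AEL95} N. Alon, J. Edmonds, M. Luby. Linear time erasure codes with nearly optimal recovery. FOCS 1995.
\bibitem[ALMSS98]{ALMSS98} S. Arora, C. Lund, R. Motwani, M. Sudan, M. Szegedy. Proof verification and the hardness of approximation problems. J. ACM, 1998.
\bibitem[AS98]{AS98} S. Arora, S. Safra. Probabilistic checking of proofs: a new characterization of NP. J. ACM, 1998.
\bibitem[AW09]{AW09} S. Aaronson, A. Wigderson. Algebrization: a new barrier in complexity theory. ACM ToCT, 2009.
\bibitem[Bat68]{Bat68} K. Batcher. Sorting networks and their applications. AFIPS 1968.
\bibitem[BCFGRS17]{BCFGRS17} E. Ben-Sasson, A. Chiesa, M. Forbes, A. Gabizon, M. Riabzev, N. Spooner. Zero knowledge protocols from succinct constraint detection. TCC 2017.
\bibitem[Ben64]{Ben64} V. Bene\v s. Optimal rearrangeable multistage connecting networks. Bell Syst. Tech. J., 1964.
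\bibitem[BNZ26]{BNZ26} M. Bafna, Q. T. Nguyen, T. Zhang. Gap amplification for local Hamiltonians with combinatorial soundness. arXiv:2610.04952.
\bibitem[BS08]{BS08} E. Ben-Sasson, M. Sudan. Short PCPs with polylog query complexity. SIAM J. Comput., 2008.
\bibitem[BV26]{BV26} M. Bafna, N. Vyas. Preprint on private PCPs and product expansion, 2026. Corollary 8.6, as quoted in \cite{PF26}.
\bibitem[Din07]{Din07} I. Dinur. The PCP theorem by gap amplification. J. ACM, 2007.
\bibitem[DSS01]{DSS01} Y. Dodis, A. Sahai, A. Smith. On perfect and adaptive security in exposure-resilient cryptography. EUROCRYPT 2001.
\bibitem[GJ26]{GJ26} W. Gay, F. G. Jeronimo. Constant-query PCPs of length $O(n\log n)$ for Circuit-SAT via code-to-PCP holography. arXiv:2611.37771.
\bibitem[GMR89]{GMR89} S. Goldwasser, S. Micali, C. Rackoff. The knowledge complexity of interactive proof systems. SIAM J. Comput., 1989.
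\bibitem[Gol19]{Gol19} O. Goldreich. On constructing expanders for any number of vertices. Note, 2019.
\bibitem[GOS24]{GOS24} T. Gur, J. O'Connor, N. Spooner. Perfect zero-knowledge PCPs for \#P. STOC 2024. arXiv:2403.11941.
\bibitem[GOS25]{GOS25} T. Gur, J. O'Connor, N. Spooner. A zero-knowledge PCP theorem. STOC 2025. arXiv:2411.07972.
\bibitem[IKOS07]{IKOS07} Y. Ishai, E. Kushilevitz, R. Ostrovsky, A. Sahai. Zero-knowledge from secure multiparty computation. STOC 2007.
\bibitem[ISN87]{ISN87} M. Ito, A. Saito, T. Nishizeki. Secret sharing scheme realizing general access structure. Globecom 1987.
\bibitem[KPT97]{KPT97} J. Kilian, E. Petrank, G. Tardos. Probabilistically checkable proofs with zero knowledge. STOC 1997.
\bibitem[LCH14]{LCH14} S.-J. Lin, W.-H. Chung, Y. S. Han. Novel polynomial basis and its application to Reed--Solomon erasure codes. FOCS 2014.
\bibitem[PF26]{PF26} I. Park, C. Fan. Zero knowledge for free up to linear query bounds: quasilinear-size constant-query zero-knowledge PCPs. arXiv:2610.29066.
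\bibitem[PS94]{PS94} A. Polishchuk, D. Spielman. Nearly-linear size holographic proofs. STOC 1994.
\bibitem[RS07]{RS07} J. Radhakrishnan, M. Sudan. On Dinur's proof of the PCP theorem. Bull. AMS, 2007.
\bibitem[ZOGS26]{ZOGS26} H. Zeilberger, J. O'Connor, T. Gur, N. Spooner. Zero-knowledge PCPs of quasilinear size via locally simulatable sheaf codes. Cryptology ePrint 2026/1868.
\end{thebibliography}
\end{document}
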